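\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Dom}{\mathcal{D}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\hh}{\mathsf{h}}

\title{Mean-field critical behaviour of spread-out Heisenberg\\ and $O(N)$ models above four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the classical $O(N)$ spin model on $\Zd$, $d>4$, with a ferromagnetic interaction of long but finite range. For every $N\geq1$, and in particular for the Heisenberg model, we prove that the critical two-point function is asymptotic to a multiple of $|x|^{2-d}$. We also show that the susceptibility and correlation length have exponents $\gamma=1$ and $\nu=\frac12$, that the critical spin field scales to the Gaussian free field, and that the spontaneous magnetisation vanishes at the critical point. The range required is independent of $N$. Earlier results for spins of fixed length rely on correlation inequalities for one or two components. We replace these by a comparison between the model with arbitrarily shortened spins and a random walk with arbitrary killing. The comparison is proved by extending the $x$-space lace expansion analysis of Hara, van der Hofstad and Slade to a setting without translation invariance.
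\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The $O(N)$ model at criticality}

The $O(N)$ model places a unit vector $\sigma_x\in\mathbb{R}^N$ at each site of $\Zd$. The cases $N=1,2,3$ are the Ising, XY and classical Heisenberg models. Near the critical inverse temperature $\beta_c$, the two-point function, susceptibility and correlation length are expected to obey
\[
\av{\sigma_0\cdot\sigma_x}_{\beta_c}\approx |x|^{-(d-2+\eta)},\qquad
\chi\approx(\beta_c-\beta)^{-\gamma},\qquad \xi\approx(\beta_c-\beta)^{-\nu}.
\]
For $d>4$ and every $N$, the prediction is that $\eta=0$, $\gamma=1$ and $\nu=\frac12$, and that the scaling limit is Gaussian. We prove this for sufficiently spread-out interactions.

Much is known for one and two components. Aizenman \cite{Aiz} and Fr\"ohlich \cite{Fro} proved Gaussianity and mean-field bounds by combining correlation inequalities with the infrared bound \cite{FSS}. The lace expansion, which originates in \cite{BS}, was used by Sakai to find the asymptotics of the critical two-point function for the spread-out Ising model \cite{Sak07,Sak22} and the one-component $\varphi^4$ model \cite{Sak15}. Brydges, Helmuth and Holmes \cite{BHH} treated the weakly coupled $|\varphi|^4$ model with $N=1,2$. They point out that the obstacle to larger $N$ is their use of the second Griffiths inequality. Recently, Duminil-Copin, Markar, Panis and Slade \cite{DMPS} proved $\gamma=1$ and an upper bound of order $|x|^{2-d+\delta}$ for spread-out models, again for $N=1,2$.

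For $N\geq3$, the infrared bound gives one-sided information when the interaction is reflection positive. The renormalisation group applies to all $N$ for the $|\varphi|^4$ model at weak coupling, where the spins are nearly Gaussian; see \cite{BBS,ST} for $d=4$ and \cite{Park} for $d\geq4$. For spins of fixed length there are results on the limit $N\to\infty$ \cite{Kup,JHL}, but these do not describe the critical point at fixed $N$. To our knowledge, the exponents above have not previously been determined for any finite-range Heisenberg model on $\Zd$. The asymptotic formula in Theorem~\ref{thm-main} appears to be new for the XY model as well.

Our starting point is the method of Hara, van der Hofstad and Slade \cite{HHS}, devised for self-avoiding walk, percolation, lattice trees and lattice animals. They compare the two-point function with a random walk Green function whose amplitude and mass are chosen to cancel two moments of the error, and they bootstrap a pointwise bound. In those models, as in the lace expansions for spin systems cited above, an inequality known in advance bounds every line of a diagram by the translation-invariant two-point function. We have no such inequality. Instead we prove a substitute for it as part of the bootstrap.

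Walks that are not purely repulsive have been treated by other, model-specific, means in \cite{Uel,Hel,HamHel}. For percolation, comparison with random walk killed on an arbitrary set is studied by Panis and Schapira \cite{PS}.

\subsection{Main results}

Fix $d>4$. For a positive integer $L$, let
\[
\eps=(2L+1)^{-d},\qquad D(x)=\eps\,\one\{\|x\|_\infty\leq L\},\qquad \varsigma^2=\sum_x|x|^2D(x).
\]
Let $S=\sum_{n\geq0}D^{*n}$ be the Green function of the random walk with step distribution $D$. It is known \cite{Uch,HHS} that
\begin{equation}\label{Sasy}
S(x)\sim\frac{a_d}{\varsigma^2|x|^{d-2}}\quad\text{as }|x|\to\infty,\qquad a_d=\frac{d\,\Gamma(\frac d2-1)}{2\pi^{d/2}}.
\end{equation}
For finite $\Lambda\subset\Zd$ and $\beta>0$, let $\av{\cdot}_{\Lambda,\beta}$ be the measure with density proportional to
\[
\exp\Big[\frac{N\beta}{2}\sum_{x,y\in\Lambda}D(x-y)\,\sigma_x\cdot\sigma_y\Big]
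\]
with respect to independent uniform unit vectors in $\mathbb{R}^N$. The critical point is
\[
\beta_c=\inf\Big\{\beta>0:\ \sup_{\Lambda\ni0}\sum_{x\in\Lambda}\av{\sigma_0\cdot\sigma_x}_{\Lambda,\beta}=\infty\Big\}.
\]
Unless stated otherwise, the positive constants $c,C$ and those implied by $O(\cdot)$ depend only on $d$.

\begin{theorem}\label{thm-main}
Let $d>4$. There is an $L_0=L_0(d)$ such that the following holds for all $L\geq L_0$ and $N\geq1$. The critical point obeys $1\leq\beta_c\leq1+C\eps$. For $\beta\leq\beta_c$, the measures $\av{\cdot}_{\Lambda,\beta}$ converge to a limit $\av{\cdot}_\beta$ as $\Lambda\uparrow\Zd$, and
\begin{equation}\label{unif}
\av{\sigma_a\cdot\sigma_b}_{\Lambda,\beta}\leq(1+C\eps)S(a-b).
\end{equation}
There is an $A=A(d,L,N)=1+O(\eps)$ such that
\begin{equation}\label{asy}
\av{\sigma_0\cdot\sigma_x}_{\beta_c}\sim\frac{a_dA}{\varsigma^2|x|^{d-2}}\qquad\text{as }|x|\to\infty.
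\end{equation}
\end{theorem}

The next three results have the same hypotheses on $d$, $L$ and $N$. Let
\[
\chi(\beta)=\sum_x\av{\sigma_0\cdot\sigma_x}_\beta,\qquad \xi_2(\beta)^2=\chi(\beta)^{-1}\sum_x|x|^2\av{\sigma_0\cdot\sigma_x}_\beta .
\]

\begin{cor}\label{cor-exp}
For $\beta<\beta_c$ the two-point function decays exponentially. Uniformly in $\beta\in[\frac12,\beta_c)$,
\[
\chi(\beta)=\frac{1+O(\eps)}{\beta_c-\beta},\qquad \xi_2(\beta)^2=\beta\varsigma^2\,\frac{1+O(\eps)}{\beta_c-\beta}.
\]
\end{cor}

\begin{theorem}\label{thm-gff}
Under $\av{\cdot}_{\beta_c}$, the variables $R^{-(d+2)/2}\sum_xF(x/R)\sigma^i_x$, indexed by $F\in C_c(\mathbb{R}^d)$ and $1\leq i\leq N$, converge as $R\to\infty$ in moments and in finite-dimensional distributions. The limit is the centred Gaussian family with covariance
\[
\delta_{i,i'}\,\frac{a_dA}{N\varsigma^2}\iint\frac{F(x)F'(y)}{|x-y|^{d-2}}\,dx\,dy .
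\]
\end{theorem}

Let $p(\beta,\hh)$ be the infinite-volume pressure when $\hh\sum_x\sigma^1_x$ is added to the exponent. The spontaneous magnetisation is $m_*(\beta)=\lim_{\hh\downarrow0}\hh^{-1}[p(\beta,\hh)-p(\beta,0)]$.

\begin{theorem}\label{thm-mag}
We have $m_*(\beta)=0$ for all $\beta\leq\beta_c$, and $m_*$ is continuous at $\beta_c$.
\end{theorem}

The method needs a small parameter and does not cover the nearest-neighbour model. We also do not prove that $m_*(\beta)>0$ for $\beta>\beta_c$.

\subsection{Overview of the proof}\label{sec-over}

We now state the propositions from which the results will be deduced in Section~\ref{sec-proof}. Throughout, $L$ is large depending on $d$.

Functions such as $D$ and $S$ are identified with the matrices $D(x-y)$ and $S(x-y)$, so their products are convolutions. The identity matrix is $I$. Inequalities and absolute values of matrices are entrywise, and pointwise products are written with a dot. Let $S_\mu=\sum_{n\geq0}\mu^nD^n$ and
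\begin{gather*}
g=DS=S-I,\qquad g_b(x)=g(x-b),\qquad |x|_L=1+|x|/L,\qquad k(x)=|x|_L^{2-d},\\
V_a(x)=\delta_{0,x}+\eps|x|_L^{-a},\qquad V=V_{2d-4}.
\end{gather*}
Since $d>4$, we have $\sum_xV(x)\leq C$.

\begin{prop}\label{prop-rw}
For $n\geq1$,
\begin{equation}\label{heat}
c\eps n^{-d/2}\one\{|x|\leq cL\sqrt n\}\leq D^n(x)\leq C\eps n^{-d/2}e^{-c|x|^2/(nL^2)},
\end{equation}
and hence $c\eps k\leq g\leq C\eps k$. For $a>d$, we have $V_aV_a\leq C_aV_a$ and $V_aS\leq C_aS$. Moreover,
\begin{align}
\sum_ug(x-u)V(u-v)B(u-y)&\leq Cg(x-v)B(v-y)\qquad(B=g\text{ or }B=S),\label{conv1}\\
\sum_uS(x-u)k(u-v)g(u-y)&\leq Cg(x-y).\label{conv2}
\end{align}
\end{prop}

\paragraph{Environments and walks.}
An \emph{environment} is a function $r:\Zd\to[0,2]$. If $r$ has finite support, we set $\varphi_x=\sqrt{Nr_x}\,\sigma_x$ and let $Z(r)$ be the average of $\exp[\frac12\sum_{x,y}D(x-y)\varphi_x\cdot\varphi_y]$ over independent uniform spins. The corresponding Gibbs measure is $\av{\cdot}_r$, so the original model is $r=\beta\one_\Lambda$. Define
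\[
G_r(a,b)=\av{\varphi^1_a\varphi^1_b}_r=\sqrt{r_ar_b}\,\av{\sigma_a\cdot\sigma_b}_r,\qquad Q_r=I+G_rD,\qquad P_r=I+DG_r .
\]
Then $P_r$ is the transpose of $Q_r$, and $P_rD=DQ_r$.

A \emph{mark} is a pair $\alpha=(u,z)\in\Zd\times(0,1)$. We write $\E_z$ for the average over $z$ with density $\frac N2z^{N/2-1}$; note that $\E_z[N(1-z)]\leq2$. The environment $r^\alpha$ is obtained from $r$ by multiplying $r_u$ by $z$. Let
\[
f_r(\alpha)=\log Z(r)-\log Z(r^\alpha),\qquad q_r(\alpha)=r_ue^{-f_r(\alpha)} .
\]
A \emph{walk} of length $|\eta|=n\geq0$ is a sequence $\eta=(\alpha_0,\dots,\alpha_{n-1};x_n)$ with $\alpha_i=(x_i,z_i)$. A \emph{completed walk} $\gamma=(\eta,\alpha)$ has a further mark $\alpha=(x_n,z)$. We write $r^\eta$ or $r^\gamma$ for the result of applying all the marks to $r$, and $\sum_{v\in\gamma}$ for the sum over $x_0,\dots,x_n$ with multiplicity. The weights are
\[
w_r(\eta)=\prod_{i=0}^{n-1}q_{r^{\alpha_0\cdots\alpha_{i-1}}}(\alpha_i)\,D(x_{i+1}-x_i),\qquad W_r(\gamma)=w_r(\eta)\,q_{r^\eta}(\alpha).
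\]
If $\eta$ is split into $\eta_1$ followed by $\eta_2$, then $w_r(\eta)=w_r(\eta_1)w_{r^{\eta_1}}(\eta_2)$. The symbols $\int_{\eta:a\to b}$ and $\int_{\gamma:a\to b}$ denote summation over $n$ and the sites, with $x_0=a$ and $x_n=b$, together with averaging over the $z_i$. The following is a form of the representation of Brydges, Fr\"ohlich and Spencer \cite{BFS}.

\begin{prop}\label{prop-rep}
Let $r$ have finite support. Then $f_r\geq0$, and for every polynomial $F$ in $\varphi$,
\begin{equation}\label{ibp}
\av{\varphi^i_aF}_r=\sum_b\int_{\gamma:a\to b}W_r(\gamma)\,\av{\partial F/\partial\varphi^i_b}_{r^\gamma}.
\end{equation}
In particular, with $\alpha=(a,z)$,
\begin{equation}\label{walks}
Q_r(a,b)=\int_{\eta:a\to b}w_r(\eta),\qquad G_r(a,b)=\int_{\gamma:a\to b}W_r(\gamma)=\E_z\big[q_r(\alpha)P_{r^\alpha}(a,b)\big].
\end{equation}
\end{prop}

\paragraph{The bootstrap hypothesis.}
A walk shortens the spins it visits, so any expansion involves $G_r$ for irregular $r$. For $N\leq2$, correlation inequalities show that $G_r$ is increasing in $r$. Our substitute is as follows.

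For $s:\Zd\to[0,1]$ put $t=1-s$, and regard $s$ and $t$ also as diagonal matrices. Then
\[
K_s=\sum_{n\geq0}(sD)^n
\]
is the Green function of the random walk that is killed with probability $t_u$ at each visit to $u$. Call $h:\Zd\to[0,\infty)$ \emph{superharmonic} if $Dh\leq h$. Examples are $\one$, $S(\cdot-b)$ and $g_b$. A superharmonic $h$ that vanishes at infinity equals $Sm$ with $m=h-Dh\geq0$. A general $h$ is the increasing limit of the functions $\min\{h,nS\}$, which are of this kind. Thus, for a matrix $X\geq0$,
\begin{equation}\label{riesz}
XS\leq\kappa S\ \Longrightarrow\ Xh\leq\kappa h,\qquad\quad Xg\leq\kappa g\ \Longrightarrow\ XDh\leq\kappa Dh .
\end{equation}

\begin{defn}
Property $\Dom(\beta,\kappa)$ holds if, for all finitely supported $s$, all $\psi\geq0$ and all superharmonic $h$,
\[
K_s\psi\leq h\quad\Longrightarrow\quad Q_{\beta s}\psi\leq\kappa h .
\]
\end{defn}

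Since $K_s$ is increasing in $s$, the premise, for any $s$, then gives $Q_r\psi\leq\kappa h$ for all finitely supported $r\leq\beta s$. In particular, $\Dom(\beta,\kappa)$ implies $\Dom(\beta',\kappa)$ for $\beta'<\beta$. It also implies $Q_r,P_r\leq\kappa S$ and $G_r\leq2\kappa S$ for $r\leq\beta$.

\begin{prop}\label{prop-env}
Let $\beta\leq2$ and assume $\Dom(\beta,3)$. For every environment $r\leq\beta$, the quantities $f_{r\one_\Lambda}$, $Q_{r\one_\Lambda}$, $G_{r\one_\Lambda}$ have limits $f_r$, $Q_r$, $G_r$ as $\Lambda\uparrow\Zd$. With these definitions, \eqref{walks} and $\Dom(\beta,3)$ hold without restriction on the supports. For $r,r'\leq\beta$ and $\alpha=(u,z)$,
\begin{gather}
0\leq f_r(\alpha)\leq C\eps N(1-z),\qquad |f_{r'}(\alpha)-f_r(\alpha)|\leq C\eps N(1-z)\,(V|r'-r|)(u),\label{flip}\\
\E_z|q_{r'}(\alpha)-q_r(\alpha)|\leq C(V|r'-r|)(u),\label{qlip}\\
|G_{r'}(a,b)-G_r(a,b)|\leq C\sum_uS(a-u)\,(V|r'-r|)(u)\,S(u-b).\label{Glip}
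\end{gather}
\end{prop}

We write $\beta$ also for the constant environment. The matrices $G_\beta$ and $Q=Q_\beta=P_\beta$ are invariant under the symmetries of $\Zd$. The next proposition is the lace expansion.

\begin{prop}\label{prop-lace}
Let $\beta\leq2$ and assume $\Dom(\beta,3)$. For each completed walk $\gamma$,
\begin{equation}\label{Rbd}
P_{\beta^\gamma}=(I+R_\gamma)Q,\qquad |R_\gamma(u,b)|\leq Cg(u-b)\sum_{v\in\gamma}V(v-b).
\end{equation}
Also, $G_\beta=\Pi Q$ for a $\Zd$-symmetric function $\Pi$ with $|\Pi-\beta I|\leq C\eps V_{d+4}$.
\end{prop}

Let $h_b=K_s(t\cdot g_b)$. The influence of the environment $\beta s$ on a walk located at $u$ will be measured by
\begin{equation}\label{Udef}
U(u)=t_u+\eps^{-1}(Dh_u)(u).
\end{equation}
The second term counts loops from $u$ on which killing occurs. It bounds a long-range interaction whose sign we do not know. The following model-independent estimate shows that the killing dominates this interaction, however irregular $s$ is.

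\begin{prop}\label{prop-kill}
For all $s$ and $b$, the function $h_b$ is superharmonic, $h_b\leq g_b$, and $K_s(U\cdot g_b)\leq Ch_b$.
\end{prop}

The main step is next. Part (a) is the argument of \cite{HHS}, and part (b) extends it to all environments.

\begin{prop}\label{prop-main}
Let $\beta\in[1,2]$ and assume $\Dom(\beta,3)$.

(a) We have $\beta\leq1+C\eps$ and $Q=HS_\mu$, where $\mu\in[1-C\eps,1]$ and $H$ is a function with $|H-I|\leq C\eps V_{d+1/2}$. Moreover, $\mu=1$ if and only if $\sum_xQ(x)=\infty$.

(b) For every $s:\Zd\to[0,1]$ there is a matrix $X$ such that
\[
Q_{\beta s}=XK_{\mu s},\qquad |X-I|\,S\leq C\eps S .
\]
\end{prop}

The last proposition takes the place of the usual continuity argument.

\begin{prop}\label{prop-open}
Let $\beta_0\in[1,2)$ and assume $\Dom(\beta_0,2)$. Suppose that there is a finite $\chi_0$ such that $Q_rh\leq\chi_0h$ for all $r\leq\beta_0$ and all superharmonic $h$. Then $\Dom(\beta,3)$ holds for some $\beta\in(\beta_0,2]$.
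\end{prop}

Propositions~\ref{prop-rep}, \ref{prop-env} and \ref{prop-open} are proved in Section~\ref{sec-rep}. Propositions~\ref{prop-lace}, \ref{prop-rw}, \ref{prop-kill} and \ref{prop-main} are proved in Sections~\ref{sec-lace}, \ref{sec-rw}, \ref{sec-kill} and \ref{sec-err}, in that order.

\section{Proof of the main results}\label{sec-proof}

\subsection{The two-point function}

\begin{prop}\label{prop-boot}
Property $\Dom(\beta_c,3)$ holds, $1\leq\beta_c\leq1+C\eps$, and $\mu=1$ at $\beta=\beta_c$.
\end{prop}

\begin{proof}
Since $q_r(u,z)\leq r_u$, we have $Q_s\leq K_s$, so $\Dom(1,1)$ holds. Let $\beta_*$ be the supremum of the $\beta\in[1,2]$ for which $\Dom(\beta,3)$ holds. For finitely supported $s$, the entries of $Q_{\beta s}$ are continuous in $\beta$. Hence $\Dom(\beta_*,3)$ holds, and Proposition~\ref{prop-main} applies at $\beta_*$.

It gives $\beta_*\leq1+C\eps<2$. By \eqref{riesz}, it also gives $|X|h\leq(1+C\eps)h$ for superharmonic $h$. Since $K_{\mu s}\leq K_s$, we obtain the improved property $\Dom(\beta_*,1+C\eps)$. If $\mu<1$, then also
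\[
Q_{\beta_*s}h\leq|X|S_\mu h\leq\frac{2h}{1-\mu},
\]
and Proposition~\ref{prop-open} contradicts the definition of $\beta_*$. Thus $\mu=1$.

It follows that $\sum_xG_{\beta_*}(x)=\infty$, so $\beta_c\leq\beta_*$ by Fatou's lemma. For $\beta<\beta_*$, apply $\Dom(\beta_*,3)$ with the constant $s=\beta/\beta_*$ and $\psi=\one$. This gives
\begin{equation}\label{chibd}
Q_r\one\leq\frac{3}{1-\beta/\beta_*}\qquad(r\leq\beta).
\end{equation}
Therefore $\beta_c=\beta_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The preceding proof gives $P_r\leq(1+C\eps)S$ for $r\leq\beta_c$. The last formula in \eqref{walks} then yields \eqref{unif}.

Next we show, by induction on the degree of the polynomial $F$, that $\av{F}_{r\one_\Lambda}$ converges for every $r\leq\beta_c$. By Proposition~\ref{prop-env}, the weights $W_{r\one_\Lambda}$ of completed walks from $a$ to $b$ converge pointwise to $W_r$, and their integrals converge to the integral of $W_r$. By Scheff\'e's lemma, they converge in $L^1$. Since spins are bounded, \eqref{ibp} advances the induction. This proves that $\av{\cdot}_\beta$ exists and that \eqref{ibp} holds in infinite volume.

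At $\beta_c$ we have $G_{\beta_c}=(\Pi H)S$, with $|\Pi H|\leq CV_{d+1/2}$. Consider $\sum_y(\Pi H)(y)S(x-y)$ for fixed $L$. The terms with $|y|>|x|/2$ contribute at most a multiple of $|x|^{3/2-d}$. By \eqref{Sasy} and dominated convergence, the others contribute $(\sum_y(\Pi H)(y)+o(1))S(x)$. This proves \eqref{asy}, with $A=\beta_c^{-1}\sum_y(\Pi H)(y)=1+O(\eps)$.
\end{proof}

We will use the following version of Khas'minskii's lemma.

\begin{lemma}\label{lem-khas}
Let $n_\Omega(\eta)$ be the number of marks of $\eta$ in $\Omega\subset\Zd$. Suppose that $\lambda Q_{r'}\one_\Omega\leq\frac12$ for all $r'\leq r$, where $\lambda>0$. Then, for $T\leq\infty$,
\[
\int_{\eta:\,x_0=a,\ |\eta|\leq T}w_r(\eta)(1+\lambda)^{n_\Omega(\eta)}\leq2\sup_{r'\leq r,\ a'}\int_{\eta:\,x_0=a',\ |\eta|\leq T}w_{r'}(\eta).
\]
\end{lemma}

\begin{proof}
Expand $(1+\lambda)^{n_\Omega}$ as a sum of $\lambda^j$ over sets of $j$ marks in $\Omega$, and split $\eta$ at the chosen times. Bound the last segment by the supremum. Each of the other $j$ segments, together with a factor $\lambda$, then contributes at most $\frac12$.
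\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-exp}]
A walk from $0$ to $x$ has length at least $\|x\|_\infty/L$. Exponential decay therefore follows from \eqref{chibd} and Lemma~\ref{lem-khas}, with $\Omega=\Zd$ and $T=\infty$.

Apply Proposition~\ref{prop-main}(b) at $\beta_c$, with the constant $s=\beta/\beta_c$. By \eqref{riesz}, $X\one=1+O(\eps)$. Hence
\[
1+\beta\chi(\beta)=(XK_s\one)(0)=\frac{1+O(\eps)}{1-\beta/\beta_c},
\]
which gives the formula for $\chi$.

Let $\Pi_0=\sum_x\Pi(x)=\beta+O(\eps)$ and $\Pi_2=\sum_x|x|^2\Pi(x)=O(\eps\varsigma^2)$. The zeroth and second moments of the identity $G_\beta=\Pi+\Pi DG_\beta$ give $\xi_2^2=\beta\chi\,(\varsigma^2+\Pi_2/\Pi_0^2)$. The formula for $\xi_2$ follows.
\end{proof}

\subsection{The scaling limit}

In this subsection and the next, constants may also depend on $L$, $N$ and $\beta$.

\begin{proof}[Proof of Theorem~\ref{thm-gff}]
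Let $\beta=\beta_c$. Fix test functions $F_1,\dots,F_{2n}$, on which constants may depend. Let $F_j^R(x)=R^{-(d+2)/2}F_j(x/R)$ and $\Phi_j=\sum_xF_j^R(x)\varphi_x^{i_j}$. Odd moments vanish by symmetry, and the covariances converge by \eqref{asy}. It suffices to prove Wick's rule up to an error $o(1)$.

By repeated use of \eqref{ibp}, $\av{\Phi_1\cdots\Phi_{2n}}_\beta$ is a sum over the pairings that respect components. Each pairing contributes
\[
\int W_\beta(\gamma_1)\,W_{\beta^{\gamma_1}}(\gamma_2)\cdots W_{\beta^{\gamma_1\cdots\gamma_{n-1}}}(\gamma_n),
\]
with the endpoints of each walk summed against its pair of functions $F_j^R$. The integral over $\gamma_n:a\to b$ is $G_{\beta^{\gamma_1\cdots\gamma_{n-1}}}(a,b)$. By \eqref{Glip} and \eqref{conv1}, this differs from $G_\beta(a,b)$ by at most
\[
C\sum_{j<n}\sum_{v\in\gamma_j}S(a-v)S(v-b).
\]
To bound the resulting error, split $\gamma_j$ at $v$ and bound each of its two parts by $CS$. Every other walk contributes a bounded factor. Since $(S|F^R_j|)(v)\leq CR^{1-d/2}(1+|v|/R)^{2-d}$, the error is at most
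\[
C\sum_vR^{4-2d}(1+|v|/R)^{8-4d}\leq CR^{4-d}.
\]
Treating $\gamma_{n-1},\dots,\gamma_2$ in the same way gives Wick's rule. Gaussian laws are determined by their moments, so the proof is complete.
\end{proof}

\subsection{The magnetisation}

\begin{proof}[Proof of Theorem~\ref{thm-mag}]
Let $\beta\leq\beta_c$, $r=\beta\one_\Lambda$ and $M=\sum_x\varphi^1_x$. We use \eqref{ibp} as above and append a step to each completed walk, which does not change the total weight. This gives
\begin{equation}\label{gas}
\av{e^{\hh M}}_r=\sum_{n\geq0}\frac{(\hh^2/2)^n}{n!}\int w_r(\eta_1)\,w_{r^{\eta_1}}(\eta_2)\cdots w_{r^{\eta_1\cdots\eta_{n-1}}}(\eta_n),
\end{equation}
where the walks start in $\Lambda$ and have positive length. Let $\ell=\sum_i|\eta_i|$ and fix $\theta\in(0,1)$. We consider two cases.

\smallskip\noindent\emph{Case 1: $\ell\leq\theta|\Lambda|$.}
For $\delta\leq\frac12$ and $r'\leq\beta$, \eqref{flip} gives $q_{(1-\delta)r'}\geq e^{-C_0\delta}q_{r'}$. By $\Dom(\beta,3)$ with $s=1-\delta$,
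\[
\int_{\eta:\,x_0=a}e^{-C_0\delta|\eta|}w_{r'}(\eta)\leq(Q_{(1-\delta)r'}\one)(a)\leq3/\delta .
\]
This case therefore contributes at most $\exp[(C_0\delta\theta+2\hh^2/\delta)|\Lambda|]$ to \eqref{gas}. For small $\hh>0$ we take $\delta=\hh/\sqrt\theta$ and obtain $\exp[C\sqrt\theta\,\hh|\Lambda|]$.

\smallskip\noindent\emph{Case 2: $\ell>\theta|\Lambda|$.}
Fix the starting points and lengths of the walks. We will show that the integral in \eqref{gas} is then at most $C_\theta^ne^{-c_\theta\ell}$.

Read the marks in order, and write the current environment as $\beta s$. Call a mark $(u,z)$ \emph{good} if $s_u>\frac12$ just before it and $z\leq2^{-2/N}$. The condition on $z$ has probability $\frac12$, and a good mark lowers $s_u$ by at least a constant $c$. At each step, the good marks and the remaining marks each have total weight at most $\beta/2\leq\frac23$. If we insert a factor $\frac14$ for each good mark, the weight per step is at most $\frac56$. Configurations with at most $\ell/10$ good marks thus have weight at most $4^{\ell/10}(\frac56)^\ell\leq(0.96)^\ell$.

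For the other configurations, let $\Lambda$ be a cube tiled by cubic cells of volume $v$, where $v$ is large depending on $\theta$. Put $T=\lfloor\theta v/40\rfloor$. Cut the walks, at deterministic times, into at most $n+\ell/T$ consecutive pieces of length at most $T$. A cell is \emph{heavy} for a piece if the earlier pieces have placed at least $T$ good marks in it. A cell receives at most $2T$ good marks while it is not heavy, and $2T|\Lambda|/v\leq\ell/20$. Hence at least $\ell/20$ marks fall in heavy cells.

Consider a piece that starts in the environment $\beta s$, and let $\Omega$ be the union of its heavy cells. The sum of $t$ over a heavy cell is at least $cT$. By \eqref{heat}, there is a $j\leq Cv^{2/d}$ such that the function $D^jt$ is at least $c\theta\one_\Omega$. Also $D^jt\leq\sum_{i\leq j}(sD)^it$, because the right side is the probability of being killed by time $j$. Since the function $K_st$ is at most $1$, we obtain
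\[
K_s\one_\Omega\leq Cv^{2/d}/\theta .
\]
By $\Dom(\beta,3)$, Lemma~\ref{lem-khas} applies with $\lambda=c\theta v^{-2/d}$. Its right side is at most $6\sum_{\|x\|_\infty\leq TL}S(x)\leq CT^2$. Integrating the pieces from last to first, we bound the weight of these configurations by
\[
(CT^2)^{n+\ell/T}(1+\lambda)^{-\ell/20}.
\]
Since $T^{-1}\log T=o(\lambda)$ as $v\to\infty$, a large enough $v$ gives the bound $C_\theta^ne^{-c_\theta\ell}$. After summation over lengths, starting points and $n$, Case 2 contributes at most $\exp[C'_\theta\hh^2|\Lambda|]$.

\smallskip
Let $\Lambda\uparrow\Zd$ and then $\hh\downarrow0$. The two cases give $m_*(\beta)\leq C\sqrt\theta$, and $\theta$ is arbitrary. Finally, $p$ is continuous, and is convex and even in $\hh$. Hence $m_*$ is nonnegative and is an infimum of continuous functions of $\beta$. It is therefore continuous wherever it vanishes.
\end{proof}

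\section{The walk representation}\label{sec-rep}

\subsection{Integration by parts}

\begin{proof}[Proof of Proposition~\ref{prop-rep}]
Let $\varphi$ be uniform on the sphere of radius $\sqrt{Nr_a}$ in $\mathbb{R}^N$. Then $\sqrt z\,\varphi$ is uniform in the ball, and the divergence theorem gives $\E[\varphi^iF(\varphi)]=r_a\E_z\E[(\partial_iF)(\sqrt z\,\varphi)]$. Applying this at the site $a$, to $F$ times the Gibbs weight, we obtain
\[
\av{\varphi^i_aF}_r=\E_z\,q_r(\alpha)\Big[\av{\partial F/\partial\varphi^i_a}_{r^\alpha}+\sum_yD(y-a)\av{\varphi^i_yF}_{r^\alpha}\Big],\qquad\alpha=(a,z).
\]
Iteration gives \eqref{ibp}, provided that the total weight of walks of length $n$ tends to zero. In $w_r(\eta)$, the factors $e^{-f}$ multiply to $Z(r^\eta)/Z(r)$, which is bounded. At a site with $j$ marks, the remaining factors of the $q$'s have average at most
\[
2^j\prod_{i<j}\E_z[z^i]=2^j\prod_{i<j}\frac{N}{N+2i}\leq C_N2^{-j}.
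\]
Since $r$ has finite support, the total weight is at most a multiple of $2^{-n}$. This proves \eqref{ibp}, and the choice $F=\varphi^1_b$ gives \eqref{walks}.

By \eqref{walks}, $(G_rD)(u,u)=r_ue_u(r)$, where
\begin{equation}\label{edef}
e_u(r)=\E_z\big[e^{-f_r(\alpha)}(DQ_{r^\alpha})(u,u)\big]\geq0,\qquad\alpha=(u,z).
\end{equation}
Direct differentiation gives $\frac{d}{dy}\log Z(r^{(u,y)})=\frac{N}{2y}(G_{r^{(u,y)}}D)(u,u)$. Therefore
\begin{equation}\label{fform}
f_r(u,z)=\frac N2\,r_u\int_z^1e_u(r^{(u,y)})\,dy,
\end{equation}
which is nonnegative.
\end{proof}

\subsection{Change of environment}

For two environments $r,r'$, we telescope the difference $W_{r'}-W_r$, using $r'$ before a given mark and $r$ after it. Summing over the part of the walk after that mark gives
\begin{equation}\label{tele}
G_{r'}(a,b)-G_r(a,b)=\sum_u\int_{\eta:a\to u}w_{r'}(\eta)\,\E_z\Big[\big(q_{(r')^\eta}(\alpha)-q_{r^\eta}(\alpha)\big)P_{r^\gamma}(u,b)\Big],
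\end{equation}
where $\alpha=(u,z)$ and $\gamma=(\eta,\alpha)$. The same formula holds for $Q_{r'}-Q_r$, with $P_{r^\gamma}$ replaced by $P_{r^\gamma}D=DQ_{r^\gamma}$. The sums converge absolutely for finite supports. They also do so whenever the matrices $Q$ and $P$ are uniformly bounded by a multiple of $S$, since $SS$ is finite for $d>4$.

In the next lemma, environments vanish outside a finite set $\Lambda$, and $\theta$ ranges over the functions $\Zd\to[0,1]$.

\begin{lemma}\label{lem-lip}
Let $\beta\leq2$, and suppose that $Q_r\leq4S$ for all $r\leq\beta\one_\Lambda$. Then $f_r(u,z)\leq C\eps N(1-z)$ for these $r$. Given $r,r'\leq\beta\one_\Lambda$, define
\[
(\mathcal T\psi)(u)=\sup_\theta\sum_y(DQ_{\theta\cdot r'})(u,y)\,\psi(y)\,g(y-u).
\]
Suppose that $\psi\geq|r'-r|$ is bounded and that $\mathcal T\psi\leq C_1\eps\psi$, where $C_1$ depends only on $d$. Then, for all $\theta$ and $\alpha=(u,z)$,
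\[
|f_{\theta\cdot r'}(\alpha)-f_{\theta\cdot r}(\alpha)|\leq C\eps N(1-z)\psi(u),\qquad \E_z|q_{\theta\cdot r'}(\alpha)-q_{\theta\cdot r}(\alpha)|\leq C\psi(u).
\]
The choice $\psi=V|r'-r|$ is always admissible.
\end{lemma}

\begin{proof}
By \eqref{edef}, $e_u\leq4g(0)\leq C\eps$, so \eqref{fform} gives the first claim. The map $\mathcal T$ is monotone, subadditive and positively homogeneous on nonnegative functions. It obeys $\mathcal T\psi\leq C\eps V\psi$, because $g(x)^2\leq C\eps V(x)$. With $VV\leq CV$, this proves the last claim.

Let $\tau=|r'-r|$, and define the bounded functions
\[
\Delta(u)=\sup_\theta\E_z|q_{\theta\cdot r'}(\alpha)-q_{\theta\cdot r}(\alpha)|,\qquad
\Phi(u)=\sup_{\theta,z}\frac{|f_{\theta\cdot r'}(\alpha)-f_{\theta\cdot r}(\alpha)|}{N(1-z)} .
\]
Since $f\geq0$, we have $\Delta\leq\tau+4\Phi$. Applying the same marks to $\theta\cdot r'$ and $\theta\cdot r$ only changes $\theta$. Hence \eqref{tele} gives
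\[
|(DQ_{\theta\cdot r'}-DQ_{\theta\cdot r})(u,u)|\leq4(\mathcal T\Delta)(u)\qquad\text{for all }\theta.
\]
Inserting this into \eqref{edef} and \eqref{fform} yields $\Phi\leq C\eps\tau+C\eps\Phi+C\mathcal T\Delta$. For large $L$, it follows that
\[
\Phi\leq C\eps\tau+C\mathcal T\Delta,\qquad \Delta\leq C\psi+C\mathcal T\Delta .
\]
We iterate the second inequality. The remainder after $n$ steps is at most $(C\eps)^n\sup\Delta$, so $\Delta\leq C\sum_{n\geq0}(CC_1\eps)^n\psi\leq C\psi$. The first inequality now gives $\Phi\leq C\eps\psi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-env}]
Lemma~\ref{lem-lip} gives \eqref{flip} and \eqref{qlip} for finite supports. Since $V$ is summable, $f_{r\one_\Lambda}(\alpha)$ converges, the limit does not depend on how $\Lambda\uparrow\Zd$, and these bounds pass to the limit.

Define $Q_r$ and $G_r$ by the walk sums in \eqref{walks}. Fatou's lemma extends $\Dom(\beta,3)$, and the bounds $Q_r,P_r\leq3S$, to all supports. Thus \eqref{tele} holds for all $r,r'\leq\beta$, and together with \eqref{qlip} it gives \eqref{Glip}. Taking $r'=r\one_\Lambda$ in \eqref{Glip} and using dominated convergence, we find that $G_{r\one_\Lambda}\to G_r$. Hence also $Q_{r\one_\Lambda}\to Q_r$.
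\end{proof}

\subsection{Increasing $\beta$}

\begin{proof}[Proof of Proposition~\ref{prop-open}]
Fix a finite $\Lambda$. Let $\kappa(\beta)$ be the best constant in $\Dom(\beta,\cdot)$ when $s$ is required to vanish outside $\Lambda$, and let
\[
\kappa'(\beta)=\max_{r\leq\beta\one_\Lambda}\max_{a,b}\frac{Q_r(a,b)}{S(a-b)}\leq\kappa(\beta).
\]
The matrices $Q_r-I$ vanish outside a fixed finite set of entries and are continuous in $r$. Hence $\kappa'$ is continuous. Also $\kappa(\beta)$ is finite, because $\psi\leq K_s\psi\leq h$ and $D^n(a-b)h(b)\leq h(a)$ for every $n$.

Suppose that $\beta\in[\beta_0,2]$ and $\kappa'(\beta)\leq4$. Let $K_s\psi\leq h$, with $s$ supported in $\Lambda$. We apply \eqref{tele} for $Q$, with $r'=\beta_0s$ and $r=\beta s$. By Lemma~\ref{lem-lip}, the absolute difference of the $q$'s has average at most $C(\beta-\beta_0)$. Since $r^\gamma\leq\beta s$, we also have $DQ_{r^\gamma}\psi\leq\kappa(\beta)h$. Therefore
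\[
Q_{\beta s}\psi\leq2h+C(\beta-\beta_0)\kappa(\beta)\,Q_{\beta_0s}h\leq\big[2+C(\beta-\beta_0)\chi_0\kappa(\beta)\big]h .
\]
Choose $\beta_1\in(\beta_0,2]$, independently of $\Lambda$, with $C(\beta_1-\beta_0)\chi_0\leq\frac13$. For $\beta\leq\beta_1$, we have shown that $\kappa'(\beta)\leq4$ implies $\kappa'(\beta)\leq\kappa(\beta)\leq3$. Since $\kappa'$ is continuous and $\kappa'(\beta_0)\leq2$, it follows that $\kappa'(\beta_1)\leq3$, and so $\kappa(\beta_1)\leq3$. As $\Lambda$ was arbitrary, $\Dom(\beta_1,3)$ holds.
\end{proof}

\section{The lace expansion and its diagrams}\label{sec-lace}

We generate the expansion by repeatedly discarding the older part of the history of the walk, in the manner of van der Hofstad and Holmes \cite{HofHol}. The diagrams are those of self-avoiding walk, with each vertex replaced by a line $V$.

\begin{proof}[Proof of Proposition~\ref{prop-lace}]
For a family of matrices $B=(B_\gamma)$ indexed by completed walks, define a new family by
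\[
(\mathcal LB)_\gamma(u,b)=\sum_{a,y}D(u-a)\int_{\eta:a\to y}w_{\beta^\gamma}(\eta)\,\E_z\Big[\big(q_{\beta^{\gamma\eta}}(\alpha)-q_{\beta^\eta}(\alpha)\big)B_{\gamma'}(y,b)\Big],
\]
where $\alpha=(y,z)$ and $\gamma'=(\eta,\alpha)$. Let $P$ denote the family $(P_{\beta^\gamma})$. Multiplying \eqref{tele} by $D$ on the left, with $r'=\beta^\gamma$ and $r=\beta$, gives $P=Q+\mathcal LP$. With $R^{(n)}=\mathcal L^nI$, iteration yields
\begin{equation}\label{iter}
P_{\beta^\gamma}=\sum_{j=0}^{n-1}R^{(j)}_\gamma Q+(\mathcal L^nP)_\gamma .
\end{equation}

Define $\bar R^{(n)}$ in the same way as $R^{(n)}$, but with the absolute value of the difference of the $q$'s. We claim that
\begin{equation}\label{Rn}
\bar R^{(n)}_\gamma(u,b)\leq C^n\eps^{n-1}g(u-b)\sum_{v\in\gamma}V(v-b)\qquad(n\geq1).
\end{equation}
By \eqref{qlip}, this absolute difference has average at most $C\sum_{v\in\gamma}V(v-y)$. Since $DQ_{\beta^\gamma}\leq3g$, the case $n=1$ follows.

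For the induction step, split $\eta$ at the site $v'\in\gamma'$ that appears in the bound for $\bar R^{(n)}_{\gamma'}$. The two parts, including the initial factor $D$, have total weight at most $9g(u-v')S(v'-y)$. It remains to observe that
\begin{align*}
\sum_{y,v'}V(v-y)\,g(u-v')S(v'-y)\,g(y-b)V(v'-b)
&\leq Cg(u-b)\sum_yV(v-y)S(y-b)g(y-b)\\
&\leq C\eps\,g(u-b)V(v-b).
\end{align*}
The first inequality is \eqref{conv1}. The second uses $S(x)g(x)\leq C\eps V(x)$ and $VV\leq CV$. This proves \eqref{Rn}.

All sums in \eqref{iter} are therefore absolutely convergent. The remainder is at most $3\bar R^{(n)}_\gamma S$ in absolute value, and this tends to zero. We obtain \eqref{Rbd} with $R_\gamma=\sum_{n\geq1}R^{(n)}_\gamma$.

Finally, take for $\gamma$ the single mark $\alpha=(0,z)$. By \eqref{walks}, $G_\beta=\Pi Q$ with
\[
\Pi(x)=\E_z\big[q_\beta(\alpha)(I+R_\alpha)(0,x)\big].
\]
This function is $\Zd$-symmetric by construction. By \eqref{flip} and \eqref{Rbd},
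\[
|\Pi(x)-\beta\delta_{0,x}|\leq Cg(x)V(x)\leq C\eps V_{3d-6}(x),
\]
and $3d-6\geq d+4$.
\end{proof}

\section{Random walk and convolution bounds}\label{sec-rw}

\begin{proof}[Proof of Proposition~\ref{prop-rw}]
The Fourier transform of $D$ is a product of Dirichlet kernels. For $p\in[-\pi,\pi]^d$ it obeys
\[
|\hat D(p)|=\prod_{i=1}^d\Big|\frac{\sin((L+\frac12)p_i)}{(2L+1)\sin(p_i/2)}\Big|\leq e^{-c\min\{L|p|,1\}^2}.
\]
We use the Gaussian bound for $|p|\leq1/L$. Elsewhere we use $|\hat D|^n\leq e^{-c(n-2)}|\hat D|^2$ and Parseval's identity. This gives
\begin{equation}\label{four}
\int_{[-\pi,\pi]^d}|\hat D(p)|^n\min\{L|p|,1\}^j\,dp\leq C\eps n^{-(d+j)/2}\qquad(n\geq2,\ j=0,3).
\end{equation}

The coordinates of the random walk are independent, so it suffices to prove \eqref{heat} in one dimension. There, $D^n$ is symmetric and unimodal, and $D^n\leq C/(L\sqrt n)$ by \eqref{four}. For $|x|\geq L\sqrt n$, unimodality and Hoeffding's inequality give $D^n(x)\leq C|x|^{-1}e^{-x^2/(8nL^2)}$. This proves the upper bound. By the uniform bound and Chebyshev's inequality, the set $cL\sqrt n<|x|\leq2L\sqrt n$ has probability at least $\frac14$ if $c$ is small. Unimodality then gives the lower bound. Summing \eqref{heat} over $n$ gives the bounds on $g$.

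Since one of $|x|$ and $|y|$ is at least $|x+y|/2$,
\begin{equation}\label{3G}
|x|_L^{-a}|y|_L^{-a}\leq2^a|x+y|_L^{-a}\big(|x|_L^{-a}+|y|_L^{-a}\big).
\end{equation}
For $a>d$ we have $\eps\sum_x|x|_L^{-a}\leq C_a$, so \eqref{3G} gives $V_aV_a\leq C_aV_a$. In the sum $\eps\sum_y|y|_L^{-a}k(x-y)$, the terms with $|x-y|\geq|x|/2$ contribute at most $C_ak(x)$, and the others at most $C_a|x|_L^{2-a}$. Hence $V_aS\leq C_aS$.

By the Cauchy--Schwarz inequality and $d>4$,
\begin{equation}\label{bubble}
\eps\sum_uk(u-x)k(u-y)\leq C\qquad\text{for all }x,y.
\end{equation}
Two applications of \eqref{3G}, followed by \eqref{bubble}, give
\[
\eps\sum_uk(x-u)k(u-v)^2k(u-y)\leq Ck(x-v)k(v-y).
\]
This proves \eqref{conv1} for $B=g$. For $B=S$ there is the additional term $g(x-y)V(y-v)$. It is at most $Cg(x-v)S(v-y)$, because $k(x-y)k(y-v)\leq k(x-v)$.

In \eqref{conv2}, write $S=I+g$. The first part contributes at most $g(x-y)$. For the second, apply \eqref{3G} to $k(x-u)k(u-y)$ and then use \eqref{bubble}.
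\end{proof}

\section{The killed random walk}\label{sec-kill}

\begin{proof}[Proof of Proposition~\ref{prop-kill}]
Let $(\omega_n)$ be the random walk with step distribution $D$. Given the walk, declare each $n\geq0$ to be a \emph{killing time} independently with probability $t(\omega_n)$. Let $\zeta$ be the first killing time. Then
\[
h_b(x)=\E_x[g_b(\omega_\zeta);\ \zeta<\infty].
\]
Since $g_b(\omega_n)$ is a nonnegative supermartingale, $h_b\leq g_b$. Moreover,
\begin{equation}\label{hb}
h_b=t\cdot g_b+s\cdot Dh_b .
\end{equation}
As $Dh_b\leq g_b$, this shows that $h_b\geq Dh_b$, with equality where $t=0$.

Let $\mathsf H$ be the matrix $DK_st$. By \eqref{Udef}, $U(u)-t_u\leq C\sum_y\mathsf H(u,y)k(y-u)$. We multiply by $g_b(u)$ and apply \eqref{3G} to $k(y-u)k(u-b)$. This gives
\begin{equation}\label{split}
U(u)g_b(u)\leq t_ug_b(u)+Ck(u-b)(Dh_b)(u)+C\sum_{R=1,2,4,\dots}R^{2-d}J_R(u),
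\end{equation}
where
\[
J_R(u)=\sum_{y:\,|y-u|_L\leq R}\mathsf H(u,y)g_b(y).
\]
Now apply $K_s$. The first term gives $h_b$. By $K_s\leq S$, \eqref{conv2} and \eqref{riesz}, the second gives at most $CDh_b\leq Ch_b$. Since $\sum_RR^{4-d}<\infty$, it suffices to prove that
\begin{equation}\label{JR}
K_sJ_R\leq CR^2h_b .
\end{equation}
We do so by comparing killing within distance $RL$ with killing within a time of order $R^2$.

Fix $u$, and let $\Omega=\{y:|y-u|_L\leq R\}$. Let $\zeta'\geq\zeta$ be the first killing time at which the walk is in $\Omega$, and let
\[
h'(x)=\E_x[g_b(\omega_{\zeta'});\ \zeta'<\infty].
\]
Since $\zeta'=\zeta$ when $\omega_\zeta\in\Omega$, we have $J_R(u)\leq(Dh')(u)$. The first paragraph, with $t$ replaced by $t\cdot\one_\Omega$, shows that $h'=Sm$ for some $m\geq0$ supported in $\Omega$. By Proposition~\ref{prop-rw},
\[
(Dh')(u)\geq c\eps R^{2-d}\sum_ym(y),\qquad (D^{T+1}h')(u)\leq C\eps T^{1-d/2}\sum_ym(y).
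\]
We may therefore choose an integer $T\leq CR^2$, depending only on $d$ and $R$, so that $(D^{T+1}h')(u)\leq\frac12(Dh')(u)$.

Let $\psi_T(x)=\E_x[g_b(\omega_\zeta);\ \zeta<T]$. By the Markov property, the event $\zeta'\geq T$ contributes at most $D^Th'$ to $h'$. The event $\zeta'<T$ implies $\zeta<T$, so by optional stopping it contributes at most $\psi_T$. Thus $h'\leq\psi_T+D^Th'$. Applying $D$ and evaluating at $u$, we obtain
\[
J_R(u)\leq(Dh')(u)\leq2(D\psi_T)(u).
\]
The function $\psi_T=\sum_{n<T}(sD)^n(t\cdot g_b)$ does not depend on the choice of $u$, and $D\psi_T\leq g_b$. Writing $D=sD+tD$, we conclude that
\[
K_sD\psi_T\leq K_s\psi_T+h_b=\sum_{n<T}(sD)^nh_b+h_b\leq(T+1)h_b .
\]
This proves \eqref{JR}.
\end{proof}

\section{The main error estimate}\label{sec-err}

In this section we prove Proposition~\ref{prop-main}. We assume throughout that $\beta\in[1,2]$ and that $\Dom(\beta,3)$ holds.

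\subsection{The constant environment}

This part follows \cite{HHS}. We give the details because we need their precise dependence on $L$.

\begin{proof}[Proof of Proposition~\ref{prop-main}(a)]
Let $F=D\Pi$. By Proposition~\ref{prop-lace}, $(I-F)Q=I$ and $|F-\beta D|\leq C\eps V_{d+4}$. Let
\[
F_0=\sum_xF(x),\qquad F_2=\varsigma^{-2}\sum_x|x|^2F(x).
\]
Both are equal to $\beta+O(\eps)$.

Let $\psi_R(x)=(1+|x|/R)^{-3}$. Then $\sum_xQ(x)\psi_R(x)$ is finite, and
\[
|\psi_R(x-y)/\psi_R(x)-1|\leq(1+|y|/R)^3-1 .
\]
Since $F$ has a finite third absolute moment, $F\psi_R=(F_0+o(1))\psi_R$ uniformly in $x$ as $R\to\infty$. Summing the identity $(I-F)Q=I$ against $\psi_R$ and letting $R\to\infty$, we find that
\begin{equation}\label{F0}
1-F_0=\Big(\sum_xQ(x)\Big)^{-1}\geq0 .
\end{equation}
Hence $\beta\leq1+C\eps$, and $F_0,F_2=1+O(\eps)$.

Define
\[
\lambda=\frac1{F_2+1-F_0},\qquad \mu=\lambda F_2,\qquad E=(I-\mu D)-\lambda(I-F).
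\]
Then $\lambda=1+O(\eps)$, $\mu\in[1-C\eps,1]$ and $|E|\leq C\eps V_{d+4}$. By \eqref{F0}, $\mu=1$ exactly when $Q$ is not summable. The choice of $\lambda$ and $\mu$ ensures that $\sum_xE(x)=\sum_x|x|^2E(x)=0$. By symmetry and Taylor's theorem, $|\hat E(p)|\leq C\eps\min\{L|p|,1\}^3$.

For $n\geq1$, we now have two estimates:
\begin{align}
|(ED^n)(x)|&\leq C\eps^2n^{-(d+3)/2},\label{E1}\\
|(ED^n)(x)|&\leq C\eps^2\big(|x|_L^{-d-4}+e^{-c|x|^2/(nL^2)}\big)\qquad(x\neq0).\label{E2}
\end{align}
The first follows from \eqref{four}, and is immediate for $n=1$. The second follows from \eqref{heat}, on dividing $\sum_yE(y)D^n(x-y)$ according to whether $|y|\geq|x|/2$. We use \eqref{E1} for $n\geq|x|_L^{(2d+1)/(d+1)}$ and \eqref{E2} for smaller $n\geq1$. Summing over $n$, and including the term $n=0$, gives
\[
|ES_\mu|\leq C\eps V_{d+1/2}.
\]

Multiplying $QE=Q(I-\mu D)-\lambda I$ by $S_\mu$ gives $Q=\lambda S_\mu+(ES_\mu)Q$. The convolutions converge absolutely, because $SS$ is finite. Iteration yields $Q=HS_\mu$ with $H=\lambda\sum_{n\geq0}(ES_\mu)^n$. The bound on $H-I$ follows from $V_aV_a\leq C_aV_a$.
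\end{proof}

\subsection{General environments}

\begin{proof}[Proof of Proposition~\ref{prop-main}(b)]
Fix $s$. Proposition~\ref{prop-kill} and $\Dom(\beta,3)$ give
\begin{equation}\label{QU}
Q_r(U\cdot g_b)\leq Ch_b\leq Cg_b\qquad\text{for all }r\leq\beta s\text{ and all }b .
\end{equation}
By \eqref{Udef} and \eqref{hb}, the function $U$ is bounded and
\begin{equation}\label{hU}
(Dh_v)(v)\leq h_v(v)\leq C\eps U(v).
\end{equation}

\smallskip\noindent\emph{Step 1: the weight of a mark.}
Apply Lemma~\ref{lem-lip} with $r'=\beta s\one_\Lambda$ and $r=\beta\one_\Lambda$. By \eqref{QU} and \eqref{hU}, $(\mathcal TU)(u)\leq C(Dh_u)(u)\leq C\eps U(u)$, so $\psi=2U$ is admissible. Letting $\Lambda\uparrow\Zd$, we obtain
\[
\E_z|f_{(\beta s)^\eta}(\alpha)-f_{\beta^\eta}(\alpha)|\leq C\eps U(u)\qquad\text{for every }\eta,\text{ with }\alpha=(u,z).
\]
Let $\Delta(\eta,\alpha)=q_{(\beta s)^\eta}(\alpha)-q_{\beta^\eta}(\alpha)$. If $\theta_u$ is the product of the values $z_i$ of the marks of $\eta$ at $u$, then
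\[
\Delta(\eta,\alpha)=\beta\theta_u\big[s_ue^{-f_{(\beta s)^\eta}(\alpha)}-e^{-f_{\beta^\eta}(\alpha)}\big].
\]
We know that $\beta=1+O(\eps)$ and $\E_zf=O(\eps)$. Also, $1-\theta_u$ is at most the number $n_u(\eta)$ of marks of $\eta$ at $u$. Therefore
\begin{equation}\label{Dl}
\E_z|\Delta(\eta,\alpha)|\leq CU(u),\qquad \E_z|\Delta(\eta,\alpha)+t_u|\leq C\eps U(u)+t_un_u(\eta).
\end{equation}

\smallskip\noindent\emph{Step 2: extraction of the killing term.}
Use \eqref{tele} for $Q$, with $r'=\beta s$ and $r=\beta$, and insert \eqref{Rbd}. The result is
\begin{equation}\label{QY}
Q_{\beta s}=Q+(Y-Q_{\beta s}t)DQ,
\end{equation}
where $Y=Y_1+Y_2$ and, with $\alpha$ a mark at the endpoint of $\eta$ and $\gamma=(\eta,\alpha)$,
\begin{align*}
Y_1(a,x)&=\int_{\eta:a\to x}w_{\beta s}(\eta)\,\E_z[\Delta(\eta,\alpha)+t_x],\\
Y_2(a,x)&=\sum_u\int_{\eta:a\to u}w_{\beta s}(\eta)\,\E_z[\Delta(\eta,\alpha)R_\gamma(u,x)].
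\end{align*}
We claim that
\begin{equation}\label{Ybd}
|Y|\,g\leq C\eps g .
\end{equation}
The proof takes absolute values inside all sums, so it also justifies \eqref{QY}.

For $Y_1$, split $\eta$ at one of its marks at $x$. Since $(Q_r-I)(x,x)\leq6g(0)\leq C\eps$ for $r\leq\beta$,
\[
\int_{\eta:a\to x}w_{\beta s}(\eta)\,n_x(\eta)\leq C\eps Q_{\beta s}(a,x).
\]
By \eqref{Dl}, $|Y_1(a,x)|\leq C\eps Q_{\beta s}(a,x)U(x)$. Hence $|Y_1|g_b\leq C\eps g_b$, by \eqref{QU}.

For $Y_2$, the bounds \eqref{Rbd} and \eqref{conv1} give
\[
\sum_x|R_\gamma(u,x)|\,g_b(x)\leq C\sum_{v\in\gamma}g_v(u)g_b(v).
\]
We use the first bound of \eqref{Dl} and split $\eta$ at $v$. The part of the walk after $v$ sees an environment $r\leq\beta s$. Thus
\[
(|Y_2|g_b)(a)\leq C\sum_vQ_{\beta s}(a,v)\,g_b(v)\sup_{r\leq\beta s}\big(Q_r(U\cdot g_v)\big)(v).
\]
By \eqref{QU} and \eqref{hU}, the supremum is at most $Ch_v(v)\leq C\eps U(v)$. A further application of \eqref{QU} gives $|Y_2|g_b\leq C\eps g_b$. This proves \eqref{Ybd}.

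\smallskip\noindent\emph{Step 3: inversion.}
Substitute $Q=HS_\mu$ in \eqref{QY}, multiply on the right by $I-\mu D$, and add $\mu Q_{\beta s}tD$ to both sides. Since $I-\mu D+\mu tD=I-\mu sD$, we obtain
\[
Q_{\beta s}(I-\mu sD)=X,\qquad X=H+Q_{\beta s}tD(\mu I-H)+YDH .
\]
By part (a) and Proposition~\ref{prop-rw}, both $|H-I|S$ and $|\mu I-H|S$ are at most $C\eps S$. By \eqref{QU} and $t\leq U$, we have $Q_{\beta s}tg\leq Cg$. Together with \eqref{Ybd} and $DS=g$, these bounds show that the products above converge absolutely and that $|X-I|S\leq C\eps S$.

Finally,
\[
Q_{\beta s}=X\sum_{j<n}(\mu sD)^j+Q_{\beta s}(\mu sD)^n .
\]
The last term is at most $3SD^n$, which tends to zero. Therefore $Q_{\beta s}=XK_{\mu s}$.
\end{proof}

\end{document}
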